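\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[The optimal dimension in Assouad's theorem]
{The optimal dimension in Assouad's embedding theorem and quasi-isometric embeddings of rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a Carnot group, or any homogeneous group, of homogeneous dimension $Q$, and let $0<s<1$. We prove that the snowflake $(G,d_G^s)$ admits a bi-Lipschitz embedding into $\R^N$ if and only if $N>Q/s$. This includes $G=\R^n$, for which Assouad obtained the optimal dimension when $n=1$. The proof adapts the stage construction of Lewicka and Li, in which successive corrugations share their cost among all the codimensions. As an application, we find the least dimension of a real hyperbolic space into which a given rank one symmetric space embeds quasi-isometrically; for the complex hyperbolic plane it equals $6$. We also show that the same criterion, with $Q$ the Assouad dimension, holds for every doubling metric space once $N$ exceeds twice its Nagata dimension, and hence always when $s\le 1/2$.
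\end{abstract}
\maketitle

\section{Introduction}

In this paper, a technique from the {\em convex integration} of isometric immersions is carried over to metric geometry, where it determines the least possible dimension in {\em Assouad's embedding theorem}. Given a metric space $(X,d)$ and an exponent $s\in(0,1)$, we ask for which $N$ there exists a {\em snowflake embedding}:
\begin{equation}\label{SE}
\begin{split}
& C^{-1}d(p,p')^s\le |f(p)-f(p')|\le C\,d(p,p')^s\quad\mbox{for all } p,p'\in X,\\
& \mbox{where } f:X\to\R^N \mbox{ and } C\ge 1.
\end{split}
\end{equation}
Assouad \cite{As} proved that (\ref{SE}) can be solved for some $N$ exactly when $X$ is doubling, that is, when its Assouad dimension $\dim_AX$ is finite. A necessary condition on $N$ is $N>\dim_AX/s$, see Lemma \ref{lem_nec}. Assouad showed that it is sufficient for the real line, by means of generalized von Koch curves. For $X=\R^n$, products of these curves require $N\ge n(\lfloor 1/s\rfloor+1)$, while David and Toro \cite{DT} reached $N=n+1$ for $s$ close to $1$. Naor and Neiman \cite{NN} found that $N$ can be kept bounded as $s\to1$. Tao \cite{Tao} and Ryoo \cite{Ry} achieved this together with the optimal distortion, for the Heisenberg group and for all Carnot groups, respectively. To our knowledge, the least $N$ as a function of $s$ has remained unknown already for the plane and for the Heisenberg group.

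\begin{table}[ht]
\centering
\begin{tabular}{||c|c|c||c||}
\hline
space $X$ & exponent $s$ & sufficient dimension & reference\\ \hline
$\R$ & any & $N>1/s$ & \cite{As}\\ \hline
$\R^n$ & any & $N= n(\lfloor 1/s\rfloor+1)$ & \cite{As}\\ \hline
$\R^n$ & close to $1$ & $N=n+1$ & \cite{DT}\\ \hline
doubling & $s>1/2$ & large, independent of $s$ & \cite{NN,DS}\\ \hline
Carnot group & $s>1/2$ & large, independent of $s$ & \cite{Tao,Ry}\\ \hline
homogeneous group & any & $N>Q/s$ & this paper\\ \hline
doubling & any & $N>\max\{1/s,2\}\dim_AX$ & this paper\\ \hline
\end{tabular}
\vspace{2mm}
\caption{Target dimensions in which (\ref{SE}) is solvable.}
\vspace{-4mm}
\end{table}

A {\em homogeneous group} is a simply connected nilpotent Lie group $G$ whose Lie algebra has a basis $X_1,\ldots,X_n$, with weights $w_i\ge1$, such that $X_i\mapsto\lambda^{w_i}X_i$ defines an automorphism $\delta_\lambda$ for every $\lambda>0$. We equip $G$ with a left-invariant distance $d_G$ that induces its topology and satisfies $d_G(\delta_\lambda p,\delta_\lambda p')=\lambda d_G(p,p')$. Euclidean spaces are examples, and so are Carnot groups with their Carnot-Carath\'eodory distances. A ball of radius $r$ has Haar measure $cr^Q$ with $Q=\sum_iw_i$, so that $\dim_AG=Q$. Our main result says that for these spaces the necessary condition is also sufficient:

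\begin{theorem}\label{th_main}
Let $G$ be a homogeneous group and let $s\in(0,1)$. There exists an embedding $f:G\to\R^N$ as in (\ref{SE}) if and only if:
$$N>\frac{Q}{s}.$$
\end{theorem}

Thus the snowflaked plane embeds in $\R^3$ exactly for $s>2/3$, and the snowflaked first Heisenberg group embeds in $\R^5$ exactly for $s>4/5$. We do not optimize the constant $C$ in (\ref{SE}). Whether the optimal distortion of \cite{Tao,Ry} can be attained in the optimal dimension is left open.

\medskip

As an application, we find the least dimensions for two weaker notions of embedding:

\begin{theorem}\label{th_app}
\begin{itemize}
\item[(i)] A nonabelian Carnot group, or any ball in it, embeds quasisymmetrically into $\R^N$ if and only if $N\ge Q+1$.
\item[(ii)] Let $m\ge2$. The least dimension of a real hyperbolic space that contains a quasi-isometric copy of the complex hyperbolic $m$-space is $2m+2$. For the quaternionic hyperbolic $m$-space it is $4m+4$, and for the Cayley hyperbolic plane it is $24$.
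\end{itemize}
\end{theorem}

For a general metric space there is a second, topological obstruction to (\ref{SE}). It disappears in the range of general position, measured by the Nagata dimension $\dim_{Nag}X$. In that range a softer argument, which uses no corrugations, applies to all spaces:

\begin{theorem}\label{th_doub}
Let $X$ be a doubling metric space, $s\in(0,1)$ and $N\ge 2\dim_{Nag}X+1$. There exists an embedding as in (\ref{SE}) if and only if $N>\dim_AX/s$.
\end{theorem}

Since $\dim_{Nag}X\le\dim_AX$ by \cite{LR}, every $N>\max\{1/s,2\}\dim_AX$ is sufficient. In particular, for $s\le1/2$ the condition $N>\dim_AX/s$ characterizes solvability of (\ref{SE}) among all metric spaces. This fails for $s>1/2$, because the $n$-skeleton of the $(2n+2)$-simplex has Assouad dimension $n$ and, by the van Kampen-Flores theorem, does not embed in $\R^{2n}$. Note that Theorem \ref{th_doub} says nothing about $G$ when $N\le2\dim G$.

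\subsection{The main technical contribution}

Assume that $N>Q/s$, and set:
\begin{equation}\label{beta}
k=N-n,\qquad v_i=\frac{w_i}{s}>1,\qquad \beta=\frac1k\sum_{i=1}^n(v_i-1).
\end{equation}
Since $N>\sum_iv_i>n$, we have $k\ge1$ and $0<\beta<1$. We work on the tube $\T=G\times(-1,1)^k$, with points $(p,y)$ and projection $\pi(p,y)=p$. For $r>0$ and a small parameter $\epsilon>0$, consider the left-invariant frame:
$$E^r=\big(\epsilon r^{v_1}X_1,\ldots,\epsilon r^{v_n}X_n\big).$$
We call a smooth Riemannian metric $h$ on $\T$ {\em $r$-admissible} if its Gram matrix $H$ in the frame $(E^r,\partial_y)$, and the first derivatives of $H$ along this frame, satisfy:
\begin{equation}\label{adm}
K^{-1}\Id\le H\le K\,\Id,\qquad \|\nabla H\|_0\le\kappa_1.
\end{equation}
Theorem \ref{th_main} is obtained by iterating the following statement.

\begin{theorem}\label{th_stage}\textup{[STAGE]}
If $N>Q/s$, then there exist constants $K,R,C_1\ge2$ and $\kappa_1,\epsilon\in(0,1)$ with the following property. For every $r>0$ and every $r$-admissible metric $h$, there is a smooth embedding $\Phi:\T\to G\times[-\frac12,\frac12]^k$ such that $R^2\Phi^*h$ is $(r/R)$-admissible and:
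$$\dist_{E^r}\big(\pi\Phi(p,y),p\big)\le C_1\quad\mbox{for all }(p,y)\in\T.$$
\end{theorem}

To pass from $r$ to $r/R$, one must stretch each direction $X_i$ by the factor $R^{v_i-1}$, while the tube may become only $R$ times thinner. A corrugation of slope $\sigma$ stretches one direction by $\sigma$ and reduces the thickness by about $\sigma$. The decisive observation comes from Lewicka and Li \cite{LL}, and from its precursor \cite{Lew}: the cost of a corrugation is charged only to the normal direction that carries it. Cycling through the $k$ normal directions therefore divides the exponent of the total cost by $k$. In \cite{LL} the cost is the growth of the second fundamental form, and the result is the quotient $d_*/k$, with $d_*$ the number of primitive metrics. Here the cost is the loss of thickness, and the result is the quotient $\beta$ in (\ref{beta}). The requirement $\beta<1$ is precisely $N>Q/s$.

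Three further ingredients are needed. First, our corrugations are steep and must carry an embedded tube, so we use a profile with flat crests, parametrized essentially by arclength. Second, a nonabelian group has no global linear phase in the direction of a commutator, and we replace it by a bounded oscillating function. Third, each corrugation distorts the metric by a constant factor. These factors would accumulate and give only a bi-H\"older map, so every stage begins with a few corrugations that erase the inherited distortion.

\subsection{Comparison with the literature}

Corrugations go back to Nash \cite{Nash} and Kuiper \cite{Kui}. For recent progress on the regularity of isometric immersions and of solutions to the Monge-Amp\`ere system, we refer to \cite{CHIL,In,LL}. The link between Nash's method and Assouad's theorem is due to Tao \cite{Tao}, who added oscillations orthogonal to the derivatives of the current map. Coloring a cover so that overlapping oscillations do not interfere is a device of \cite{Nash,As}. Absorbing constant losses into a large ratio of scales is also how Wenger and Young \cite{WY} construct H\"older maps into Carnot groups.

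For $s=1$, nonabelian Carnot groups embed in no Euclidean space, as Semmes \cite{Se} deduced from Pansu's differentiation theorem. Bonk and Schramm \cite{BS} used Assouad's theorem to embed Gromov hyperbolic spaces of bounded growth into real hyperbolic spaces of some large dimension. Theorem \ref{th_app} identifies that dimension for rank one symmetric spaces, the lower bound resting on Pansu's work \cite{Pa}.

For ultrametric spaces, the optimal dimension of a bi-Lipschitz embedding was found in \cite{LM}. Nagata dimension was brought into this subject by Lang and Schlichenmaier \cite{LS}. Our proof of Theorem \ref{th_doub} borrows the use of the Lov\'asz local lemma from \cite{NN}. From Gromov and Guth \cite{GG} it takes the plan of first finding a random map of small multiplicity and then putting it in general position. The multiplicity estimate is a discrete form of the local nondeterminism of Gaussian fields, see \cite{Pitt}.

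\subsection{Organization of the paper}

Section \ref{sec_prep} contains the lemmas on almost flat frames, the statement of a single {\em step}, and the necessity of the dimension bound. Theorem \ref{th_stage} is proved in section \ref{sec_stage} and iterated in section \ref{sec_iter}. Sections \ref{sec_app} and \ref{sec_doub} give the proofs of Theorems \ref{th_app} and \ref{th_doub}. The step is constructed in section \ref{sec_appA}.

\subsection{Notation}

A {\em frame} $V=(V_1,\ldots,V_n)$ on $G$ consists of smooth, pointwise independent vector fields, and $\dist_V$ is the distance of the Riemannian metric that makes them orthonormal. We write $\nabla_V^{(m)}f$ for the table of derivatives $V_{i_1}\cdots V_{i_m}f$, and $(AV)_i=\sum_jA_{ij}V_j$ for a matrix field $A$. Matrices carry the operator norm, and $\|\cdot\|_0$ is the supremum norm. A {\em smooth embedding} between manifolds of equal dimension is an injective local diffeomorphism.

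The Assouad dimension of $X$ is the infimum of those $Q$ for which, with some $C$, every $r$-separated subset of a ball of radius $r'\ge r$ has at most $C(r'/r)^Q$ points. The Nagata dimension is the least $n$ for which, with some $c$, the following holds for every $r>0$: there is a cover of $X$ by sets of diameter at most $cr$, such that each set of diameter at most $r$ meets at most $n+1$ of them.

\section{Preparatory statements}\label{sec_prep}

A frame $V$ is {\em $\kappa$-flat} if every $p\in G$ is the center of a chart $x$, onto the Euclidean ball of radius $1/\kappa$, in which $\|V_i-e_i\|_{\mathcal C^4}\le\kappa$ for all $i$. For small $\kappa$ the distance $\dist_V$ is then complete, and each chart is $2$-bi-Lipschitz on the ball of radius $1/(8\kappa)$. A smooth function $f$ is {\em $\kappa$-slow} with respect to $V$ if $\|\nabla_V^{(m)}f\|_0\le\kappa$ for $m=1\ldots4$.

\begin{lemma}\label{lem_flat}
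\begin{itemize}
\item[(i)] For every $\kappa>0$, all the frames $E^r$, $r>0$, are $\kappa$-flat once $\epsilon$ is small enough.
\item[(ii)] Let $V$ be $\kappa$-flat and let $A$ be $\kappa$-slow, with $|A|,|A^{-1}|\le M$. Then $AV$ is $\kappa'$-flat, and $\kappa$-slow functions for $V$ are $\kappa'$-slow for $AV$. Here $\kappa'\to0$ as $\kappa\to0$, with $M$ fixed. If $A=\rho\,\Id$ for a constant $\rho\in(0,1]$, one can take $\kappa'=\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
If $[X_i,X_j]=\sum_lc_{ij}^lX_l$, then $c_{ij}^l\ne0$ forces $v_i+v_j=v_l$. Hence the structure constants of $E^r$ are $\epsilon c_{ij}^l$, for every $r$. In the coordinates $x\mapsto p\exp(\sum_ix_iE_i^r)$, the group law is a polynomial that depends only on these constants and tends to addition as $\epsilon\to0$. This gives (i).

For (ii), restrict the chart at $p$ to the ball of radius $\kappa^{-1/2}$. There the fields $(AV)_i$ differ from the constant fields $\sum_jA_{ij}(p)e_j$ by $O(\kappa^{1/2})$ in $\mathcal C^4$, and it remains to make a linear change of the chart. The claim on slow functions follows from the Leibniz rule. When $A=\rho\,\Id$, use the chart $x/\rho$.
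\end{proof}

\begin{lemma}\label{lem_cover}
There exist $N_0,C$ depending only on $n$, such that the following holds for every $W\ge1$ and every $\kappa$-flat frame $V$, with $\kappa$ small in terms of $n,W$. There are points $p_j\in G$, integers $\omega_j\in\{1,\ldots,N_0\}$ and smooth functions $\chi_j:G\to[0,1]$ such that:
\begin{itemize}
\item[(i)] $\chi_j$ is supported within distance $4W$ of $p_j$, and it is $(C/W)$-slow;
\item[(ii)] at each point of $G$, some $\chi_j$ equals $1$;
\item[(iii)] $\omega_j\ne\omega_l$ whenever $j\ne l$ and $\dist_V(p_j,p_l)\le20W$.
\end{itemize}
In particular, at most $N_0$ of the supports contain any given point.
\end{lemma}

\begin{proof}
Take a maximal $W$-separated set $\{p_j\}$, with the charts $x^j$ centered at its points. Put $\chi_j=\chi(x^j/W)$, for a fixed cutoff $\chi$ equal to $1$ on $B_2$ and supported in $B_3$. By comparing volumes in a chart, each ball of radius $20W$ contains at most $N_0$ points $p_j$. The integers $\omega_j$ can thus be chosen one after another.
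\end{proof}

We now state the {\em step}. For $\rho\in(0,1]^k$, let $\T_\rho=G\times\prod_{\theta=1}^k(-\rho_\theta,\rho_\theta)$. Two features are essential: the constant $C_0$ does not depend on the slope, and only one entry of $\rho$ decreases. The proof is in section \ref{sec_appA}.

\begin{lemma}\label{lem_step}\textup{[STEP: STEEP CORRUGATION]}
Fix an odd integer $q\ge3$. There exists $C_0\ge2$ depending only on $n,k,q$, and for each $\bar\sigma\ge1$ there exists $\kappa>0$, such that the following holds. Let $V$ be a $\kappa$-flat frame, $\sigma:G\to[1,\bar\sigma]$ a $\kappa$-slow function, and $\rho\in(0,1]^k$. Fix $i\in\{1,\ldots, n\}$ and $\theta\in\{1,\ldots, k\}$, and define $\tilde V,\tilde\rho$ by changing one entry of $V$ and one of $\rho$:
$$\tilde V_i=\frac{V_i}{\sigma},\qquad \tilde\rho_\theta=\frac{\rho_\theta}{C_0\bar\sigma^{1+1/q}}.$$
Then there is a smooth embedding $\Phi:\T_{\tilde\rho}\to\T_\rho$, whose differential has a matrix $A$, from the frame $(\tilde V,\partial_y)$ to the frame $(V,\partial_y)$, satisfying:
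$$|A|,\,|A^{-1}|\le C_0,\qquad \|\nabla_{(\tilde V,\partial_y)}A\|_0\le\frac{C_0}{\tilde\rho_\theta},\qquad \dist_V(\pi\Phi(p,y),p)\le C_0.$$
\end{lemma}

Suppose that a metric $h$ on $\T_\rho$ has the Gram matrix $H$ in the frame $(V,\partial_y)$, with $M^{-1}\Id\le H\le M\,\Id$. Then $\Phi^*h$ has the Gram matrix $\tilde H=A^T(H\circ\Phi)A$ in the frame $(\tilde V,\partial_y)$. Consequently, with $C$ depending only on $C_0$ and $N$:
\begin{equation}\label{transport}
(C_0^2M)^{-1}\Id\le\tilde H\le C_0^2M\,\Id,\qquad \|\nabla\tilde H\|_0\le C\Big(\|\nabla H\|_0+\frac{M}{\tilde\rho_\theta}\Big).
\end{equation}

The last two lemmas are known, see \cite{Lu} for the first one. We include their short proofs.

\begin{lemma}\label{lem_por}
If $Z\subset\R^N$ and $\dim_AZ=N$, then for every $M\ge1$ some closed ball $\bar B(x,r)$ lies in the $(r/M)$-neighbourhood of $Z$.
\end{lemma}

\begin{proof}
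Suppose this fails for some $M$, and take an integer $b>2M\sqrt N$. When a cube is divided into $b^N$ equal subcubes, one of them must miss $Z$, since otherwise the inscribed ball would have the stated property. By iteration, the part of $Z$ in any cube is covered by $(b^N-1)^j$ cubes of relative side $b^{-j}$. Hence $\dim_AZ\le\log(b^N-1)/\log b<N$.
\end{proof}

\begin{lemma}\label{lem_nec}
If (\ref{SE}) has a solution, then $N>\dim_AX/s$.
\end{lemma}

\begin{proof}
The set $f(X)$ has Assouad dimension $\dim_AX/s\le N$. Suppose that equality holds, and take the ball from Lemma \ref{lem_por}, with an integer $M\ge4$. For $j=0\ldots M$, choose $p_j$ with $|f(p_j)-x-jre_1/M|\le r/M$. Then $|f(p_{j+1})-f(p_j)|\le3r/M$ and $|f(p_M)-f(p_0)|\ge r/2$. The triangle inequality in $X$ yields $r^{1/s}\le CM(r/M)^{1/s}$, which is false for large $M$.
\end{proof}

\section{The stage construction and a proof of Theorem \ref{th_stage}}\label{sec_stage}

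Fix an odd $q\ge3$ so large that $\bar\beta=\beta(1+1/q)<1$. With $C_0$ from Lemma \ref{lem_step}, set:
$$K=4C_0^{2n(k+1)},\qquad \Lambda=4nK.$$
The remaining constants are chosen in the order $\kappa_1$, $R$, $\epsilon$. In this section $C$ depends only on $n,k,q$. In Steps 1 and 2, $o(1)$ denotes quantities that tend to $0$ as $\kappa_1,\epsilon\to0$, uniformly on $G$ and uniformly in $r$ and $h$. We write $E=E^r$.

\medskip
\noindent{\bf Proof of Theorem \ref{th_stage}}

{\bf 1. (Preparing the normal frame)} Apply Lemma \ref{lem_cover} to $E$ with $W=1$, and define on $G$:
$$\bar H=\frac{\sum_j\chi_jH(p_j,0)}{\sum_j\chi_j}.$$
By (\ref{adm}), we have $K^{-1}\Id\le\bar H\le K\,\Id$, and $|\bar H(p)-H(p',y)|\le C\kappa_1$ whenever $\dist_E(p,p')\le1$. Subtracting the constant $H(p,0)$ before differentiating at $p$, we see that $\bar H$ is $C\kappa_1$-slow.

The Gram-Schmidt procedure gives a lower triangular $N\times N$ matrix field $L$, with positive diagonal, such that $L\bar HL^T=\Id$. It is a smooth function of $\bar H$, so it is $o(1)$-slow, and $|L|,|L^{-1}|\le K^{1/2}$. By Lemma \ref{lem_flat}, its first $n$ rows define an $o(1)$-flat frame on $G$:
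$$V_i=\sum_{j\le i}L_{ij}E_j\qquad\mbox{for } i=1\ldots n.$$
Its last $k$ rows, written as $(b_\theta,c_\theta)\in\R^n\times\R^k$, are the normal vectors. Let $\rho_0=1/(2kK^{1/2})$ and define, on $G\times(-\rho_0,\rho_0)^k$:
$$\Xi(p,y)=\Big(p\exp\Big(\sum_{\theta,j}y_\theta b_{\theta j}(p)E_j\Big),\ \sum_\theta y_\theta c_\theta(p)\Big).$$
This map takes values in $G\times[-\frac12,\frac12]^k$, and it moves the $G$-component by at most $\frac12$ in $\dist_E$.

Consider the exponential coordinates centered at any $p$, on the ball of radius $10$. There $\Xi$ differs by $o(1)$ in $\mathcal C^2$ from the linear map $(x,y)\mapsto(x,0)+\sum_\theta y_\theta(b_\theta,c_\theta)(p)$. This linear map sends $V_1(p),\ldots,V_n(p),\partial_{y_1},\ldots,\partial_{y_k}$ to the rows of $L(p)$, which are $\bar H(p)$-orthonormal, and its inverse has norm at most $K$. Hence $\Xi$ is an embedding over this ball. Points with equal images have $G$-components within distance $1$, so $\Xi$ is an embedding globally. Moreover, for small $\kappa_1,\epsilon$, the Gram matrix $H_0$ of $\Xi^*h$ in the frame $(V,\partial_y)$ satisfies:
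\begin{equation}\label{H0}
\tfrac12\Id\le H_0\le2\,\Id,\qquad\|\nabla H_0\|_0\le1.
\end{equation}

\smallskip

{\bf 2. (Erasing the inherited distortion)} The frame $V$ agrees with $E$ only up to the factor $K^{1/2}$. We correct this by corrugations whose slopes do not depend on $R$. Let:
$$\sigma_i=\Lambda^iL_{ii}\qquad\mbox{for } i=1\ldots n.$$
Since $K^{-1/2}\le L_{ii}\le K^{1/2}$, these functions take values in $[1,\Lambda^nK^{1/2}]$. Apply Lemma \ref{lem_step} for $i=1\ldots n$ in turn, with $\sigma=\sigma_i$, $\bar\sigma=\Lambda^nK^{1/2}$ and $\theta=1$. This is allowed, because by Lemma \ref{lem_flat} all the intermediate frames are $o(1)$-flat and the functions $\sigma_i$ are $o(1)$-slow for them. The resulting frame is:
$$\frac{V_i}{\sigma_i}=U_i+\sum_{j<i}\frac{L_{ij}}{L_{ii}}\Lambda^{j-i}U_j,\qquad\mbox{where } U_j=\Lambda^{-j}E_j.$$
Each coefficient in the sum is at most $K/\Lambda$ in modulus. Thus the transition matrix from $U$ to this frame is $o(1)$-slow and lies within $nK/\Lambda=\frac14$ of the identity. Replacing the frame by $U$ therefore changes the bounds on the Gram matrix by a factor of at most $2$.

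We now pull $h$ back by $\Xi$ and by these $n$ embeddings, and restrict to a tube $G\times(-\rho_1,\rho_1)^k$ with $\rho_1=1/C$. By (\ref{H0}) and (\ref{transport}), the Gram matrix $H_1$ of this metric in the frame $(U,\partial_y)$ satisfies:
\begin{equation}\label{H1}
(4C_0^{2n})^{-1}\Id\le H_1\le4C_0^{2n}\,\Id,\qquad\|\nabla H_1\|_0\le C.
\end{equation}
At this point we fix $\kappa_1$, and an upper bound for $\epsilon$, so that Steps 1 and 2 are valid.

\smallskip

{\bf 3. (Cycling through the codimensions)} For $R$ large, the following constants are at least $1$:
$$\sigma_i^*=\big(R^{v_i-1}\Lambda^{-i}\big)^{1/k}\qquad\mbox{for } i=1\ldots n.$$
We apply Lemma \ref{lem_step} another $nk$ times. For each $i=1\ldots n$, we let $\theta$ run through $1\ldots k$ and use $\sigma=\bar\sigma=\sigma_i^*$. All the frames that occur are constant diagonal multiples of $E$. By Lemma \ref{lem_flat}, they are as flat as required, provided that $\epsilon$ is small in terms of $R$.

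The $i$-th vector field is divided by $\sigma_i^*$ exactly $k$ times, so the final frame consists of:
$$(\sigma_i^*)^{-k}U_i=R^{1-v_i}E_i=RE_i^{r/R}.$$
Each codimension is used exactly once for each $i$. Since $\prod_i\sigma_i^*\le R^\beta$, all thicknesses remain at least:
$$\rho_2=\rho_1C_0^{-n}R^{-\bar\beta}.$$
By (\ref{H1}), (\ref{transport}) and the definition of $K$, the final Gram matrix $H_2$, taken in the frame $(RE^{r/R},\partial_y)$ on $G\times(-\rho_2,\rho_2)^k$, satisfies:
\begin{equation}\label{H2}
K^{-1}\Id\le H_2\le K\,\Id,\qquad\|\nabla H_2\|_0\le CR^{\bar\beta}.
\end{equation}

\smallskip

{\bf 4. (The rescaling and the conclusion)} Since $\bar\beta<1$, we can fix $R\ge2$ so large that $\rho_2\ge1/R$ and $CR^{\bar\beta-1}\le\kappa_1$. We then fix $\epsilon$. Define:
$$\Phi(p,y)=\Xi\circ\Phi_1\circ\cdots\circ\Phi_{n(k+1)}(p,y/R),$$
where $\Phi_1,\Phi_2,\ldots$ are the embeddings of Steps 2 and 3, in the order of their construction. The map $(p,y)\mapsto(p,y/R)$ sends the frame $(E^{r/R},\partial_y)$ to $R^{-1}(RE^{r/R},\partial_y)$. Hence the Gram matrix of $R^2\Phi^*h$ in the frame $(E^{r/R},\partial_y)$ is $H_2(p,y/R)$, and its derivatives are bounded by $CR^{\bar\beta-1}\le\kappa_1$. Together with (\ref{H2}), this shows that $R^2\Phi^*h$ is $(r/R)$-admissible.

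Finally, every frame $V'$ used above obeys $\dist_E\le K^{1/2}\dist_{V'}$. The displacement bound thus holds with $C_1=1+n(k+1)C_0K^{1/2}$. \qed

\section{The iteration and a proof of Theorem \ref{th_main}}\label{sec_iter}

Necessity is contained in Lemma \ref{lem_nec}, so assume that $N>Q/s$. Constants may now depend on $G,s,N$.

\medskip

{\bf 1. (Nested tubes)} Give $\mathcal M=G\times\R^k$ the complete Riemannian metric $h_0$ in which $(E^1,\partial_y)$ is orthonormal. Its restriction to $\T$ is $1$-admissible. Let $r_m=R^{-m}$ and let $F_0:\T\to\mathcal M$ be the inclusion. Repeated use of Theorem \ref{th_stage} yields embeddings $F_{m+1}=F_m\circ\Phi_m$ such that $r_m^{-2}F_m^*h_0$ is $r_m$-admissible for every $m$. Write $D_m=\dist_{E^{r_m}}$ and $v=\max_iv_i$. Then:
\begin{equation}\label{Dm}
RD_m\le D_{m+1}\le R^vD_m,\qquad D_m(p,p')=D_0(\delta_\lambda p,\delta_\lambda p')\ \mbox{ for }\lambda=r_m^{-1/s}.
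\end{equation}
We claim that for all $z=(p,y)$ and $z'=(p',y')$ in $G\times[-\frac12,\frac12]^k$:
\begin{equation}\label{two}
K^{-1/2}\min\big\{D_m(p,p'),\tfrac12\big\}\le\frac{\dist_{\mathcal M}(F_m(z),F_m(z'))}{r_m}\le K^{1/2}\big(D_m(p,p')+\sqrt k\big).
\end{equation}
The upper bound follows by mapping a short path from $z$ to $z'$. For the lower bound, take any $\tau<\min\{D_m(p,p'),\frac12\}$. The closed ball $B$ of radius $\tau$ about $z$, in the metric of the frame $(E^{r_m},\partial_y)$, is a compact subset of $\T$ and does not contain $z'$. Since $F_m$ is injective and open, every path from $F_m(z)$ to $F_m(z')$ begins with the image of a path in $B$ that joins $z$ to $\partial B$. Its length is therefore at least $K^{-1/2}r_m\tau$.

\smallskip

{\bf 2. (The limit map)} For $l>m$ we have $F_l(p,0)=F_m(z_{m,l}(p))$, where:
$$z_{m,l}(p)=\Phi_m\circ\cdots\circ\Phi_{l-1}(p,0)\in G\times[-\tfrac12,\tfrac12]^k.$$
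The displacement bound in Theorem \ref{th_stage} and (\ref{Dm}) give:
\begin{equation}\label{disp}
D_m(\pi z_{m,l}(p),p)\le C_1\sum_{j\ge m}R^{m-j}\le2C_1.
\end{equation}
By (\ref{two}), the points $F_l(p,0)$ and $F_m(p,0)$ are within distance $Cr_m$. Hence $F_m(\cdot,0)$ converges uniformly to a map $f:G\to\mathcal M$.

Let $0<D_0(p,p')\le5C_1$, and let $m\ge0$ be the least index with $D_m(p,p')\ge5C_1$. Then $D_m(p,p')\le5C_1R^v$. By (\ref{disp}), the $D_m$-distance between $\pi z_{m,l}(p)$ and $\pi z_{m,l}(p')$ lies between $C_1$ and $9C_1R^v$. We apply (\ref{two}) and let $l\to\infty$, to get:
$$C^{-1}r_m\le\dist_{\mathcal M}(f(p),f(p'))\le Cr_m.$$
On the other hand, (\ref{Dm}) shows that $\delta_\lambda(p^{-1}p')$, with $\lambda=r_m^{-1/s}$, lies in a fixed compact set that does not contain the identity $e$. Hence $d_G(p,p')^s$ is comparable to $r_m$ as well.

\smallskip

{\bf 3. (Passing to the whole group)} A small ball about $e$ is mapped by $f$ into a coordinate neighbourhood of $\mathcal M$ in which $\dist_{\mathcal M}$ is comparable to the Euclidean distance. We thus obtain a solution $f$ of (\ref{SE}) on that ball, with values in $\R^N$ and with $f(e)=0$. The maps $j^sf\circ\delta_{1/j}$ satisfy (\ref{SE}) with the same constant, on balls that exhaust $G$. By the Arzel\`a-Ascoli theorem, a subsequence converges to a solution on all of $G$. \qed

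\section{Rank one symmetric spaces and a proof of Theorem \ref{th_app}}\label{sec_app}

An embedding $f$ is $\eta$-quasisymmetric, for a homeomorphism $\eta$ of $[0,\infty)$, if for all distinct $p,p',p''$:
$$|f(p)-f(p')|\le\eta\Big(\frac{d(p,p')}{d(p,p'')}\Big)|f(p)-f(p'')|.$$
We use the following two facts about a Carnot group $G$.
\begin{itemize}
\item[(a)] Every quasisymmetric image of $G$ has Hausdorff dimension at least $Q$, see \cite{Pa,MT}.
\item[(b)] Let $f_j$ be $\eta$-quasisymmetric embeddings into $\R^N$ of balls about $e$ that exhaust $G$. Assume that $f_j(e)=0$ and that $|f_j|=1$ at some point of the unit sphere. Then a subsequence converges locally uniformly to an $\eta$-quasisymmetric embedding of $G$, see \cite[Chapter 10]{He}.
\end{itemize}

{\bf 1. (Proof of (i))} Snowflake embeddings are quasisymmetric, so Theorem \ref{th_main} with $s\in(\frac{Q}{Q+1},1)$ proves sufficiency. Conversely, if a ball embeds quasisymmetrically into $\R^N$, then rescaling and (b) give such an embedding $f$ of all of $G$. By (a), we have $N\ge Q$.

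Suppose that $N=Q$. Then $\dim_Af(G)=N$, and Lemma \ref{lem_por} provides balls $\bar B(x_j,r_j)$ that lie within $r_j/j^2$ of $f(G)$. Choose $p_j,p_j'$ whose images are within $r_j/j^2$ of $x_j$ and of $x_j+r_je_1/j$, respectively. Set:
$$f_j(p)=\frac{f(p_j\delta_{\lambda_j}p)-f(p_j)}{|f(p_j')-f(p_j)|},\qquad\mbox{where }\lambda_j=d_G(p_j,p_j').$$
These maps satisfy the assumptions of (b); let $f_\infty$ be a limit. Every point of $\R^N$ is a limit of values of $f_j$. These values are attained in a bounded set, since $|f_j(p)|\ge1/\eta(1/d_G(e,p))$. Hence $f_\infty$ is a homeomorphism onto $\R^N$. This is impossible, because a nonabelian Carnot group has topological dimension $n<Q$.

\smallskip

{\bf 2. (Proof of (ii))} Each of the listed spaces has horospherical coordinates $(p,t)\in G\times(0,\infty)$. Here $G$ is a nonabelian Carnot group, with $Q=2m$, $4m+2$ and $22$, respectively. When the maximal sectional curvature is normalized to $-1$, the distance between $(p,t)$ and $(p',t')$ equals, up to a bounded additive error:
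$$2\log\frac{d_G(p,p')+\max\{t,t'\}}{\sqrt{tt'}}.$$
The visual metric of the boundary is, away from one point, locally comparable to a power of $d_G$. The same statements hold for the real hyperbolic space $\R^N\times(0,\infty)$. For these standard facts see \cite{BS,MT}.

If $f$ is given by Theorem \ref{th_main} with $N=Q+1$, then the map $(p,t)\mapsto(f(p),t^s)$ multiplies distances by $s$, up to a bounded error. This is a quasi-isometric embedding into the real hyperbolic space of dimension $Q+2$. Conversely, a quasi-isometric embedding between geodesic Gromov hyperbolic spaces induces a quasisymmetric embedding of their boundaries \cite{BS}. If the target has dimension $N+1$, then a small ball of $G$ embeds quasisymmetrically into $\R^N$, and (i) gives $N\ge Q+1$. \qed

\section{Doubling spaces and a proof of Theorem \ref{th_doub}}\label{sec_doub}

Necessity is Lemma \ref{lem_nec}. For sufficiency, let $n=\dim_{Nag}X$ and fix $t<s$ and $Q$ with $\dim_AX<Q<tN$. Constants $C$ depend on these numbers and on the constants in the definitions of the two dimensions. They are therefore the same for all subsets and all rescalings of $X$. Since $X$ is separable, a diagonal argument allows us to assume that $X$ is finite.

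We use the Lov\'asz local lemma \cite{AlS} in the following form. Suppose that finitely many events have probability at most $P$ each, and that each is independent of the family of all but at most $D$ of the others. If $eP(D+1)\le1$, then with positive probability none of them occurs.

In Steps 1 and 2 we prove the following {\em stage}, for all large $L$, with $\ell=1/L$ and with $C_2$ independent of $L$. For every $f:X\to\R^N$ with $\Lip\,f\le L^{1-t}$, there exists $\tilde f:X\to\R^N$ such that:
\begin{equation}\label{st2}
\begin{split}
&\|\tilde f-f\|_0\le C_2,\qquad \Lip\,\tilde f\le C_2L^{1-t},\\
&|\tilde f(x)-\tilde f(x')|\ge\frac{\ell^t}{C_2\log L}\quad\mbox{whenever } \ell\le d(x,x')\le1.
\end{split}
\end{equation}

{\bf 1. (A map of small multiplicity)} Let $J$ be the least integer with $2^{-J}\le\ell/8$. For $j=0\ldots J$, let $Z_j$ be a maximal $2^{-j}$-separated set, and put $\psi_{j,z}=(2-2^jd(\cdot,z))_+$ for $z\in Z_j$. Take independent vectors $\xi_{j,z}$, uniformly distributed in the unit ball of $\R^N$, and define:
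$$u=f+\sum_{j=0}^J2^{-jt}\sum_{z\in Z_j}\psi_{j,z}\,\xi_{j,z}.$$
For every realization, $\|u-f\|_0\le C$ and $\Lip\,u\le CL^{1-t}$. Let $Y$ be a maximal $\ell$-separated set, and let $A$ be a constant, independent of $L$, to be fixed in Step 2. For $y_0\in Y$, let:
$$M(y_0)=\#\big\{y\in Y:\ d(y,y_0)\le4,\ |u(y)-u(y_0)|\le A\ell^t\big\}.$$

To bound the moments of $M(y_0)$, take $y_1,\ldots,y_m\in Y$ within distance $4$ of $y_0$. Let $d_i$ be the distance from $y_i$ to $\{y_0,\ldots,y_{i-1}\}$. If $d_i>0$, then $\ell\le d_i\le4$, and we can choose $j\in\{0,\ldots, J\}$ with $d_i/8<2^{-j}\le d_i/4$ and $z\in Z_j$ with $d(z,y_i)\le2^{-j}$. Then $\psi_{j,z}(y_i)\ge1$, while $\psi_{j,z}$ vanishes at $y_0,\ldots,y_{i-1}$. Thus the selected vectors $\xi_{j,z}$ are distinct, and $u(y_i)-u(y_0)$ does not depend on those selected for later indices. We integrate over them from the last to the first, with all other variables fixed. The probability that every $y_i$ is counted in $M(y_0)$ is then at most:
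$$\prod_{i=1}^mC(1+d_i/\ell)^{-tN}.$$
Since $tN>Q$, the sum of the $i$-th factor over $y_i\in Y$ is at most $Ci$. Summing over $y_m,\ldots,y_1$ in this order, we obtain $\mathbb E\,M(y_0)^m\le C^mm!$ for all $m$. Hence $M(y_0)$ has a bounded exponential moment, and for a larger $C$ the event $M(y_0)>C\log L$ has probability at most $L^{-Q-1}$.

This event involves only the vectors $\xi_{j,z}$ with $d(z,y_0)\le6$, so it shares variables with at most $CL^Q$ others. By the local lemma, we may fix a realization such that:
\begin{equation}\label{mult}
M(y_0)\le C\log L\quad\mbox{for all } y_0\in Y.
\end{equation}

\smallskip

{\bf 2. (General position)} Take a cover $\{U_a\}$ from the definition of the Nagata dimension, with $r=\ell/(4c+4)$. Normalize the functions $(r/2-\dist(\cdot,U_a))_+$ to a partition of unity $\{\varphi_a\}$. These functions are $(C/\ell)$-Lipschitz and their supports have diameter at most $\ell/4$. Each set $\Delta(x)=\{a:\varphi_a(x)>0\}$ has at most $n+1$ elements. By the doubling property, each ball of radius $2\ell$ meets at most $C$ supports.

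Choose $x_a\in U_a$ and independent vectors $\zeta_a$, uniformly distributed in the unit ball. Define:
$$\tilde f=\sum_a\varphi_a\,b_a,\qquad\mbox{where } b_a=u(x_a)+\ell^t\zeta_a.$$
We have $|b_a-u(x)|\le C\ell^t$ for $a\in\Delta(x)$. Hence $\|\tilde f-u\|_0\le C\ell^t$ and $\Lip\,\tilde f\le CL^{1-t}$, which gives the first line of (\ref{st2}). Also, there is a constant $A'$ such that $|u(x)-u(x')|>A'\ell^t$ implies $|\tilde f(x)-\tilde f(x')|\ge\ell^t$.

Call a pair $(\Delta(x),\Delta(x'))$ {\em critical} if $\ell\le d(x,x')\le1$ and $|u(x)-u(x')|\le A'\ell^t$. The two sets of a critical pair are disjoint. Each index $a$ occurs in at most $C\log L$ critical pairs. Indeed, fix $y_0\in Y$ within $\ell$ of $x_a$. If $a\in\Delta(x)$, then $d(x,y_0)\le2\ell$, and $x'$ lies within $\ell$ of a point counted in $M(y_0)$, provided that $A=A'+C$. The claim now follows from (\ref{mult}).

For a critical pair $(\Delta,\Delta')$ and $\tau\in(0,1)$, consider the event that the convex hulls of $\{b_a\}_{a\in\Delta}$ and $\{b_a\}_{a\in\Delta'}$ come within $\tau\ell^t$ of each other. All these vertices lie in a ball of radius $C\ell^t$. Take a $\tau$-net of at most $C\tau^{-2n}$ pairs of barycentric weights. If the event occurs, then for one pair in the net the two barycenters are within $C\tau\ell^t$. For fixed weights this has probability at most $C\tau^N$, because some weight is at least $1/(n+1)$.

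The event thus has probability at most $C\tau^{N-2n}\le C\tau$, and it shares variables with at most $C\log L$ others. For $\tau=1/(C\log L)$, the local lemma yields a realization in which none of these events occurs. This proves (\ref{st2}).

\smallskip

{\bf 3. (The iteration)} Fix $L$ so large that $L^{1-s}\ge C_2$, $L^s\ge2$ and $L^{s-t}\ge5C_2^2\log L$. Let $r_m=L^{-m}$, and start with $f_{m_0}=0$ for an integer $m_0$ with $r_{m_0}\ge\mathrm{diam}\,X$. Suppose that $\Lip\,f_m\le L^{1-t}r_m^{s-1}$. We apply (\ref{st2}) to the metric $d/r_m$ and the map $f_m/r_m^s$, and scale back. The resulting map $f_{m+1}$ satisfies:
$$\|f_{m+1}-f_m\|_0\le C_2r_m^s,\qquad\Lip\,f_{m+1}\le C_2L^{1-t}r_m^{s-1}\le L^{1-t}r_{m+1}^{s-1}.$$
So the induction continues, and $f=\lim f_m$ obeys $\|f-f_m\|_0\le2C_2r_m^s$. When $r_{m+1}\le d(x,x')\le r_m$, we compare $f$ with $f_{m+1}$ for the lower bound and with $f_m$ for the upper bound:
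$$C_2r_{m+1}^s\le\frac{L^{-t}r_m^s}{C_2\log L}-4C_2r_{m+1}^s\le|f(x)-f(x')|\le\big(L^{1-t}+4C_2\big)r_m^s.$$
This is (\ref{SE}), with a constant that does not depend on the finite subset. \qed

\section{Appendix: A proof of Lemma \ref{lem_step}}\label{sec_appA}

The map $\Phi$ will leave the coordinates other than $y=y_\theta$ unchanged, so we omit them. We may take $i=1$. Replacing $V$ by $\rho_\theta V$ and $y$ by $y/\rho_\theta$, we may also assume that $\rho_\theta=1$, by Lemma \ref{lem_flat}. Write:
$$\mu=\bar\sigma^{1+1/q},\qquad\tilde\rho=\frac1{C_0\mu}.$$
Constants $C$ depend only on $n,q$, and $C_0$ is chosen larger than all of them. By $o(1)$ we denote quantities that, for given $\bar\sigma$, become uniformly as small as we wish when first $W$ is chosen large and then $\kappa$ small. The flow of $V_1$ is denoted by $e^{tV_1}$.

\medskip

{\bf 1. (The phase)} With $\chi_j,\omega_j$ from Lemma \ref{lem_cover} and with the charts $x^j$ centered at $p_j$, set:
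$$\phi=\sum_j\chi_j\cos(\omega_jx_1^j).$$
In each chart $V_l=e_l+o(1)$ in $\mathcal C^4$, and the derivatives of $\chi_j$ are $o(1)$. Hence $\phi$ and its derivatives along $V$ of order at most $3$ are bounded by $C$. Those that involve some $V_l$ with $l\ne1$ are $o(1)$.

Along an orbit segment $t\mapsto e^{tV_1}p$, $|t|\le\pi$, we have:
$$\phi=\sum_j\chi_j(p)\cos(\omega_jt+c_j)+o(1),$$
with some constants $c_j$. The frequencies that occur here are distinct positive integers, and one of the amplitudes equals $1$. For that frequency, $\frac1\pi|\int_{-\pi}^\pi\phi\,e^{-\sqrt{-1}\,\omega_jt}\,dt|\ge1-o(1)$. The left hand side is at most the oscillation of $\phi$. Therefore:
\begin{equation}\label{osc}
\max\phi-\min\phi\ge\tfrac12\quad\mbox{on every orbit segment of length } 2\pi.
\end{equation}

\smallskip

{\bf 2. (The corrugated graph)} Let $P(t)=\frac14\int_0^t\sin^q\tau\,d\tau$. This function is $2\pi$-periodic, takes values in $[0,\frac12]$, and satisfies:
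$$|P''|\le C|P'|^{1-1/q},\qquad|P'''|\le C|P'|^{1-2/q}.$$
Define $\psi=\sigma\phi$ and $\eta=P(\psi)$. Fix $p$, and view $\sigma,\psi,\eta$ as functions of $t$ along the orbit $e^{tV_1}p$. The first three derivatives of $\psi$ are bounded by $C\sigma$. With $\upsilon=(1+\eta'^2)^{1/2}$ and $\eta'=P'(\psi)\psi'$, we get:
\begin{equation*}
\begin{split}
|\eta''|&\le|P''(\psi)|\psi'^2+C\bar\sigma\le C|\eta'|^{1-1/q}|\psi'|^{1+1/q}+C\bar\sigma\le C\mu\upsilon,\\
|\eta'''|&\le|P'''(\psi)||\psi'|^3+C\bar\sigma^2\le C|\eta'|^{1-2/q}|\psi'|^{2+2/q}+C\bar\sigma^2\le C\mu^2\upsilon.
\end{split}
\end{equation*}
Let $a(t)=\int_0^t\upsilon$, and let $\gamma$ be the arclength parametrization of the graph, so that $\gamma(a(t))=(t,\eta(t))$. Let $\alpha=\arctan\eta'$ be the tangent angle, and denote derivatives in arclength by dots. Then $\alpha'=\eta''/\upsilon^2$, $\dot\alpha=\eta''/\upsilon^3$ and $\ddot\alpha=\eta'''/\upsilon^4-3\eta'\eta''^2/\upsilon^6$, so that:
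\begin{equation}\label{curv}
|\alpha'|+|\dot\alpha|\le C\mu,\qquad|\ddot\alpha|\le C\mu^2.
\end{equation}

Consider the planar strip:
$$\Gamma(a,y)=\gamma(a)+y\,\dot\gamma(a)^\perp\qquad\mbox{for } a\in\R,\ |y|<\tilde\rho.$$
We have $\partial_a\Gamma=(1-y\dot\alpha)\dot\gamma$, and $|y\dot\alpha|\le\frac12$ when $C_0$ is large. We claim that $\Gamma$ is injective. Suppose that $\Gamma(a_1,y_1)=\Gamma(a_2,y_2)$. The first coordinates of $\gamma(a_1)$ and $\gamma(a_2)$ then differ by less than $2\tilde\rho$. By the bound on $\alpha'$ in (\ref{curv}), the tangent turns by less than one radian between these points. Hence $a\mapsto\langle\Gamma(a,y_2),\dot\gamma(a_1)\rangle$ is strictly increasing between $a_1$ and $a_2$. At both ends it takes the value $\langle\gamma(a_1),\dot\gamma(a_1)\rangle$. Thus $a_1=a_2$, and then $y_1=y_2$.

\smallskip

{\bf 3. (The averaged arclength)} Fix a smooth even $\varphi\ge0$ of integral $1$, supported in $[-5,5]$ and positive on $[-\pi,\pi]$. Let $\bar a=a*\varphi$, so that $\bar a'=\upsilon*\varphi$. We claim that:
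\begin{equation}\label{speed}
C^{-1}\sigma\le\bar a'\le C\sigma,\qquad|\bar a''|\le C\sigma.
\end{equation}
The upper bounds hold because $\upsilon\le C\sigma$, and $\sigma$ varies by $o(1)$ on intervals of length $10$. For the lower bound, (\ref{osc}) shows that on an interval of length $2\pi$ the values of $\psi$ fill an interval of length at least $\sigma/3$. The integral of $|\eta'|$ there is thus at least $\lfloor\sigma/(3\pi)\rfloor\int_0^\pi|P'|$. Since also $\upsilon\ge1$, the integral of $\upsilon$ is at least $\sigma/C$, and (\ref{speed}) follows.

We now write $(T,Y)(t,y)=\Gamma(\bar a(t),y)$ and define:
\begin{equation}\label{Phi}
\Phi\big(e^{tV_1}p,y\big)=\big(e^{T(t,y)V_1}p,\ Y(t,y)\big).
\end{equation}
Moving the base point $p$ along its orbit translates the graph and changes $a$ and $\bar a$ by the same constant. So (\ref{Phi}) is a consistent definition on $G\times(-\tilde\rho,\tilde\rho)$. Since $a(t-5)\le\bar a(t)\le a(t+5)$, we have $|T(t,y)-t|\le6$, which is the displacement bound. Also $|Y|\le\frac12+\tilde\rho<1$.

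If $\Phi(p,y)=\Phi(p',y')$, then $p'=e^{tV_1}p$ for some $|t|\le12$. The orbit of $p$ has no self-intersections for times in $[-20,20]$, by flatness. Hence $\Gamma(\bar a(0),y)=\Gamma(\bar a(t),y')$, which gives $t=0$ and $y=y'$. Thus $\Phi$ is injective.

\smallskip

{\bf 4. (The differential)} In the chart at $p$, flow the hyperplane $\{x_1=0\}$ along $V_1$. This gives coordinates $(t,u)$, with $|t|\le30$ and $|u|\le1$, in which $V_1=\partial_t$, and $V_l=\partial_{u_l}+o(1)$ in $\mathcal C^3$ for $l\ne1$. By Step 1, the derivatives of $\eta(t,u)$ of order at most $3$ are bounded in terms of $\bar\sigma$, and those that involve $u$ are $o(1)$.

The same is then true, up to order $2$, for $\upsilon,\alpha,a,\bar a$. It is also true for the smooth function $\tau(t,u)$ defined by $a(\tau,u)=\bar a(t,u)$, by implicit differentiation and because $\partial_ta\ge1$. For $|t|\le1$ we have $\Phi(t,u,y)=(T,u,Y)$, where:
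$$(T,Y)=\big(\tau,\eta(\tau,u)\big)+y\big(-\sin\alpha(\tau,u),\cos\alpha(\tau,u)\big).$$
So $\Phi$ is smooth, and the first and second derivatives of $T,Y$ that involve $u$ are $o(1)$.

Consequently, up to an error $o(1)$ in $\mathcal C^1$, the matrix $A$ is block diagonal. It is the identity on the $u$-directions, and on the $(t,y)$-plane it has the two columns:
$$\frac1\sigma\partial_t(T,Y)=\frac{\bar a'}{\sigma}(1-y\dot\alpha)\,\dot\gamma,\qquad\partial_y(T,Y)=\dot\gamma^\perp.$$
These columns are orthogonal, and by (\ref{speed}) their lengths lie between $1/C$ and $C$. Hence $|A|,|A^{-1}|\le C$. By (\ref{curv}), (\ref{speed}) and $|y|<1/\mu$, their derivatives along $\sigma^{-1}\partial_t$ and $\partial_y$ are bounded by $C\mu$, while their derivatives in $u$ are $o(1)$. Therefore $\|\nabla_{(\tilde V,\partial_y)}A\|_0\le C\mu\le C_0/\tilde\rho$, which completes the proof. \qed

\end{document}
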